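\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}\newcommand{\K}{\mathbb K}\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\epsilon}\newcommand{\bt}{\mathbf t}\newcommand{\bh}{\mathbf h}
\newcommand{\tY}{\widetilde Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Discrete Radon transforms with variable coefficients]{Averages along polynomial families of automorphisms: discrete Radon transforms with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
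We study the discrete maximal and singular Radon transforms defined by a family $\gamma_n$ of polynomial automorphisms of $\Z^d$ that depends polynomially on $n\in\Z^k$. We prove that they are bounded on $\ell^p(\Z^d)$, $1<p<\infty$, with no assumption on the group generated by the family. The main new ingredient is a dichotomy: on every orbit, either this group acts nilpotently or the averaging operators have polynomially decaying norms. In particular, the group is either nilpotent or non-amenable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A discrete Radon transform sums a function on $\Z^d$ along a family of maps $\gamma_n:\Z^d\to\Z^d$ that depends polynomially on $n\in\Z^k$. Let $Q_N=\Z^k\cap[-N,N]^k$. The two basic questions are the following.
\medskip

{\bf Problem 1.} (Maximal Radon transforms) Let
\[
\mathcal Mf(x)=\sup_{N\geq1}|\mathcal A_Nf(x)|,\qquad \mathcal A_Nf(x)=\frac1{|Q_N|}\sum_{n\in Q_N}f(\gamma_n(x)).
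\]
Is $\mathcal M$ bounded on $\ell^p(\Z^d)$?
\medskip

{\bf Problem 2.} (Singular Radon transforms) Let $K$ be a Calder\'on--Zygmund kernel, see \eqref{CZ}, and let
\[
H_Nf(x)=\sum_{|n|\leq N}K(n)f(\gamma_n(x)).
\]
Are the operators $H_N$ uniformly bounded on $\ell^p(\Z^d)$?
\medskip

The continuous versions of these problems were solved locally, for general variable families satisfying a curvature condition, by Christ, Nagel, Stein and Wainger \cite{CNSW}. In the discrete setting the translation invariant case $\gamma_n(x)=x-P(n)$ is well understood. Problem 1 was solved by Bourgain \cite{Bo}, and Problem 2 in \cite{ArOs}, \cite{StWa}, \cite{IoWa}. See \cite{MST} for maximal truncations and \cite{HKLMSW} for the recent multi-parameter theory.

Much less is known without translation invariance. Certain families, to which one can apply the Fourier transform in part of the variables, were treated in \cite{StWa}, \cite{IMSW}, \cite{MSW}. For translations along general polynomial sequences in nilpotent groups of step 2, Problem 2 was solved on $\ell^2$ by Ionescu, Magyar and Wainger \cite{IMW}, and Problem 1 on $\ell^p$ by Ionescu, Magyar, Mirek and Szarek \cite{IMMS}. In all these results the maps $\gamma_n$ generate a nilpotent group of a special kind. Our purpose is to remove every assumption on this group.

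\begin{definition}
An automorphism of $\Z^d$ is a bijection which, together with its inverse, is given by polynomials with integer coefficients. A polynomial family of degree $\leq D$ is a family $(\gamma_n)_{n\in\Z^k}$ of automorphisms of $\Z^d$ such that $\gamma_n(x)$ is a polynomial of degree $\leq D$ in $(n,x)$, with rational coefficients.
\end{definition}

A Calder\'on--Zygmund kernel is a $C^1$ function $K$ on $\R^k$ such that
\begin{equation}\label{CZ}
(1+|t|)^k|K(t)|+(1+|t|)^{k+1}|\nabla K(t)|\leq1,\qquad\sup_{N}\Big|\int_{|t|\leq N}K(t)\,dt\Big|\leq1 .
\end{equation}
Our main result is the following.

\begin{theorem}\label{Main1}
Assume $(\gamma_n)$ is a polynomial family of degree $\leq D$, $K$ is a Calder\'on--Zygmund kernel, and $1<p<\infty$. Then
\[
\|\mathcal Mf\|_{\ell^p(\Z^d)}+\big\|\sup_N|H_Nf|\big\|_{\ell^p(\Z^d)}\leq C(p,d,k,D)\|f\|_{\ell^p(\Z^d)}.
\]
\end{theorem}

Left multiplication by a sequence in $GL_m(\Z)$ with polynomial entries is a polynomial family on $\Z^{m^2}$, and it preserves $GL_m(\Z)$. So the theorem applies to all such sequences, in particular to polynomial sequences in torsion-free nilpotent groups of any step. It also applies to families such as
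\[
\gamma_n(x,y)=\big(x+ny^2,\ y+n(x+ny^2)^2\big),
\]
whose iterates have unbounded degree, and to which no finite dimensional Lie group is attached.

It is not enough to assume that the maps $\gamma_n$ are injective. For $\gamma_n(x)=(2n+1)x$ and $K(t)=t/(1+t^2)$ one has $\|H_N\|\gtrsim\log N$. To see this, test on $\mathrm{sgn}\cdot\mathbf 1_F$, where $F=-F$ is a multiplicative F\o lner set.

Theorem \ref{Main1} rests on a dichotomy.

\begin{theorem}\label{Main2}
Assume $(\gamma_n)$ is a polynomial family of degree $\leq D$ with integer coefficients and $\gamma_0=\mathrm{id}$. Let $\Gamma$ be the group it generates. There are $s,C,c>0$, depending only on $d,k,D$, and a partition $\Z^d=V'\cup V''$ into $\Gamma$-invariant sets, such that $\Gamma$ acts on $V'$ through a nilpotent group of step $\leq s$ and
\[
\|\mathcal A_N\|_{\ell^2(V'')\to\ell^2(V'')}\leq CN^{-c}.
\]
In particular, $\Gamma$ is either nilpotent or non-amenable.
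\end{theorem}

The last assertion follows because $\|\mathcal A_N\|=1$ on every non-empty invariant set when $\Gamma$ is amenable. It is a weak form of the Tits alternative. Arzhantsev and Zaidenberg \cite{ArZa} asked for the strong form, with free subgroups, for groups generated by unipotent one-parameter groups, and proved it for root subgroups of toric varieties. We do not construct free subgroups. Our constants $s,c$ come from a compactness argument and are not effective.

Let us outline the proof of Theorem \ref{Main2}. If $\|\mathcal A_N\|$ does not decay, there are finite sets that are weakly invariant under the maps $\gamma_n$. A polynomial cannot be small on a large part of its domain. Since this applies to both $\gamma_n$ and $\gamma_n^{-1}$, we find an integer point $z$ at which the vector fields $W$ generating the family are \emph{slow}:
\begin{equation}\label{slow0}
|Wa(z)|\leq N^{-1/2}|a(z)|\qquad\text{for every fixed polynomial }a.
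\end{equation}
This use of polynomials goes back to the non-divergence estimates of Margulis, see \cite{KlMa}. If $|z|\leq N^C$, iterating \eqref{slow0} produces integers of modulus less than $1$, and nilpotence follows. The difficulty is that $|z|$ may be arbitrarily large in terms of $N$.

To overcome this we filter the rational functions by the order of magnitude of their height at $z$, as in nonstandard arithmetic \cite{RoRo}. We consider the first level of the filtration on which the Lie algebra is not nilpotent. Comparing the heights of large Wronskians with their degrees, we show that a characteristic variety attached to the Lie algebra is defined over the preceding level. This step is in the spirit of the slope inequalities used in \cite{Bost}. It yields a finite dimensional quotient of the Lie algebra, whose eigenvalues are small algebraic integers and therefore vanish.

On $V'$ we need the theorem for nilpotent groups of arbitrary step, and we include a proof. It follows the scheme of \cite{Bo}, \cite{IoWa}, \cite{IMW}, \cite{IMMS}. The higher step Weyl inequality, which is left open in \cite{IMMS}, is proved directly at the level of operators.

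In section \ref{transference} we reduce matters to two statements, Theorems \ref{gap} and \ref{nil}. The first is proved in sections \ref{points} and \ref{proofgap}. The second is proved in section \ref{proofnil}, using a Weyl inequality and a sampling inequality which are established in sections \ref{weyl} and \ref{sampling}.

\section{The Lie algebra of a family and a transference argument}\label{transference}

By splitting $n$ into residue classes modulo $D!$ and composing with $\gamma_0^{-1}$, we may assume in Theorem \ref{Main1} that the family has integer coefficients and $\gamma_0=\mathrm{id}$. The Jacobian of $\gamma_t$ is then equal to $1$, so the formal inverse of $\gamma_t$, in powers of $x-\gamma_t(0)$, has coefficients in $\Z[t]$. An automorphism of degree $\leq D$ has an inverse of degree $\leq D^{d-1}$ \cite{BCW}. Hence the higher terms of the formal inverse vanish for all $t\in\Z^k$, and $\gamma_t^{-1}(x)$ is an integer polynomial of bounded degree in $(t,x)$.

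It is convenient to be more general. Let $\OO$ be a finitely generated torsion-free commutative ring and $V=\mathrm{Hom}(\OO,\Z)$. A \emph{family} is an automorphism $\gamma^*$ of $\OO[t]$ that fixes $t=(t_1,\ldots,t_k)$ and reduces to the identity at $t=0$. It defines permutations $\gamma_n$ of $V$ by $a(\gamma_nx)=(\gamma^*a)(x,n)$.

We may take for $\OO$ the ring generated by $x_1,\ldots,x_d$ and the coefficients of $\gamma$ and $\gamma^{-1}$, modulo the obvious relations and torsion. Then $V$ contains a copy of $\Z^d$ for each family of the given degrees. So we fix $\OO$ and $\gamma^*$, and uniformity in the coefficients will be automatic.

Write $\gamma^*=\sum_\alpha t^\alpha U_\alpha$ and $\mathcal E=\sum t_i\partial_{t_i}$. Then $(\gamma^*)^{-1}\mathcal E\gamma^*-\mathcal E=\sum_{\alpha\neq0}t^\alpha W_\alpha$ is a \emph{finite} sum, the $W_\alpha$ are derivations of $\OO$, and
\begin{equation}\label{UW}
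|\alpha|U_\alpha=\sum_{0\neq\beta\leq\alpha}U_{\alpha-\beta}W_\beta .
\end{equation}
Let $L_\Z$ be the Lie ring generated by the $W_\alpha$, let $L=L_\Z\otimes\Q$, and let $L=L^1\supseteq L^2\supseteq\ldots$ be its lower central series. By \eqref{UW} the formal series $\log\gamma^*$ is a Lie series in the $t^\alpha W_\alpha$, and its coefficients generate $L$. In the same way, any family $g$ on $\OO_\Q=\OO\otimes\Q$, with any number of parameters, has a Lie algebra $L_g$.

We use twice the following standard fact. Suppose $P$ is a polynomial map into a unipotent algebraic group, $P(0)=1$, and the coefficients of $\log P$ generate the Lie algebra. Then
\begin{equation}\label{dom}
(t_1,\ldots,t_l)\mapsto P(t_1)\cdots P(t_l)\quad\text{is dominant for large }l.
\end{equation}
Indeed, the Zariski closures of the images are irreducible and increasing, so they stabilize at a closed subgroup.

\begin{lemma}\label{lie}
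(a) Let $M$ be an $L$-module annihilated by some $L^r$, in which each element is killed by all but finitely many $U_\alpha$. Then each element of $M$ is killed by all sufficiently long words in the $W_\alpha$.

(b) For any $r$ there is $r'$ such that $L^{r'}\subseteq[L^r,L^r]$.

(c) For any $Y\in L^r$ there is a family $g$ such that $Y\in L_g\subseteq L^r$.
\end{lemma}

\begin{proof}
(a) Let $\mathfrak g$ be the free nilpotent Lie algebra of step $r-1$ on symbols $W_\alpha$ of weight $|\alpha|$, with a homogeneous basis $E_b$. Write $\gamma^*(t_1)\cdots\gamma^*(t_l)=\exp(\sum\Lambda_bE_b)$. Each $\Lambda_b$ is a form whose degree is the weight of $E_b$, and by \eqref{dom} these forms are algebraically independent for large $l$. Expand the exponential as $\sum_\beta\Lambda^\beta u_\beta$, where the $u_\beta$ form a homogeneous basis of the enveloping algebra. For $m\in M$ the series $\sum\Lambda^\beta u_\beta m$ is a polynomial. Hence $u_\beta m=0$ when $u_\beta$ has large weight.

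(b) For $Y\in L$ the derivation $\gamma^*Y(\gamma^*)^{-1}$ is polynomial in $t$. So (a) applies to $M=L^r/[L^r,L^r]$, which is generated as a module by the finitely many brackets of length $r$.

(c) Let $\mathfrak n_r$ be the union of those $L_g$ that lie in $L^r$. Multiplying families with independent parameters, and conjugating by $\gamma^*$, shows that $\mathfrak n_r$ is an ideal. Clearly $\mathfrak n_1=L$. If $L_g\subseteq L^r$, the commutator of $\gamma^*(s)$ and $g^*(t)$ has its Lie algebra in $L^{r+1}$, hence in $\mathfrak n_{r+1}$. So $\log\gamma^*(s)$ and $\log g^*(t)$ commute modulo $\mathfrak n_{r+1}$, and $[L,L_g]\subseteq\mathfrak n_{r+1}$. By induction $\mathfrak n_r=L^r$.
\end{proof}

Let $\mathfrak j_r\subseteq\OO_\Q$ be the ideal generated by $L^r\OO$, and let $V_r\subseteq V$ be its zero set. The ideal is $L$-stable, so $V_r$ is invariant under all $\gamma_n$. Also $V_r\subseteq V_{r+1}$.

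\begin{theorem}\label{gap}
There are $r\geq1$ and $c>0$ such that $\|\mathcal A_N\|_{\ell^2(V\setminus V_r)\to\ell^2(V\setminus V_r)}\lesssim N^{-c}$.
\end{theorem}

Next we define the universal nilpotent model. Take the free nilpotent Lie ring of step $s$ on generators $X_\alpha$, $\alpha\in\mathbb N^k$, $1\leq|\alpha|\leq D'$. Multiply its bracket by a common denominator of the Baker--Campbell--Hausdorff coefficients. In a homogeneous basis we obtain a group $\G_0=\Z^m$ whose law is given by integer polynomials. Let $A_0(n)=\sum n^\alpha X_\alpha$ and $\mu*f(x)=\sum_y\mu(y)f(y^{-1}x)$.

\begin{theorem}\label{nil}
Assume $w_j:\R^k\to\mathbb C$, $j\geq1$, are $1$-Lipschitz, supported in $[-1,1]^k$, and have integral $0$. Let $\mu_j=\sum_n2^{-jk}w_j(2^{-j}n)\delta_{A_0(n)}$. Then for $1<p<\infty$
\[
\Big\|\sup_J\Big|\sum_{j\leq J}\mu_j*f\Big|\Big\|_{\ell^p(\G_0)}\lesssim\|f\|_{\ell^p(\G_0)}.
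\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{Main1} and \ref{Main2}]
Let $r$ be as in Theorem \ref{gap}. On $V\setminus V_r$, interpolation gives $\|\mathcal A_N\|_{p\to p}\lesssim N^{-c_p}$. Both operators are bounded pointwise by $C\sum_j\mathcal A_{2^j}|f|$, so they are bounded there.

By Lemma \ref{lie}(a), $L$ acts on $\OO_\Q/\mathfrak j_r$ through a nilpotent Lie algebra of locally nilpotent derivations. Its exponential acts on the countable set $X=\mathrm{Hom}(\OO_\Q/\mathfrak j_r,\Q)\supseteq V_r$. This proves Theorem \ref{Main2}.

On $\OO_\Q/\mathfrak j_r$ the series $\log\gamma^*=\sum t^\alpha Y_\alpha$ is finite. Sending $X_\alpha$ to $Y_\alpha$ defines a representation $\pi$ of $\G_0$ by permutations of $X$, with $\pi(A_0(n))f=f\circ\gamma_n$. By Calder\'on's transference principle \cite{Ca}, Theorem \ref{nil} holds for $\pi$. A smooth average at scale $2^J$ is the telescoping sum of its dyadic differences, so $\mathcal M$ is bounded on $\ell^p(V_r)$. Finally, decompose $K$ into dyadic pieces of integral $0$, as in \cite[Section 3]{IMW}. Then $H_Nf$ differs from a partial sum of these pieces by $O(\mathcal M|f|)$.
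\end{proof}

\section{Weakly invariant sets and nonstandard points}\label{points}

In this section and the next we assume that Theorem \ref{gap} fails. We work in ultrapowers ${}^*\Z\subset{}^*\Q\subset{}^*\mathbb C$. The notation $a\lesssim b$ means $a\leq Cb$ with $C$ standard, and $C$ may depend on any standard object. The height $h$ of a rational point of projective space is the logarithm of the largest modulus of its coprime integer coordinates, and $h(g)=h(1:g)$.

\begin{proposition}\label{point}
There are an infinite $N\in{}^*\Z$ and a homomorphism $z:\OO\to{}^*\Z$ with $L_\Z$-stable kernel, such that the following holds. Let $\RR=z(\OO)$ and let $\K\subset{}^*\Q$ be its fraction field. Then no $L^r$ annihilates $\K$, and for all $g\in\K$ and $Y\in L^r$
\begin{equation}\label{slow}
|Yg|\lesssim N^{-r/2}|g|,\qquad h(Yg)\lesssim h(g)+\log N.
\end{equation}
\end{proposition}

\begin{proof}
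For each $j$ there is $N=N_j\geq j$ such that the norm of $\mathcal A_N$ on $\ell^2(V\setminus V_j)$ exceeds $\delta=N^{-1/j}$. Choose finite $E,E'\subseteq V\setminus V_j$ with $\|\mathbf 1_E\mathcal A_N\mathbf 1_{E'}\|>\delta$. Form a bipartite graph with one edge for each pair $(z,n)\in E\times Q_N$ such that $\gamma_nz\in E'$.

Delete, one at a time, vertices with fewer than $\delta^2|Q_N|/4$ remaining edges. If all edges disappeared, the matrix would be the sum of two matrices, one with row sums and one with column sums at most $\delta^2/4$. Schur's test would then bound its norm by $\delta$. So we are left with a non-empty graph in which all degrees are at least $\delta^2|Q_N|/4$.

Enumerate the functions $\varphi:V\to[0,\infty]$ of the form $|a|$ or $h(a/b)$, $a,b\in\OO$, where $h(a/b)=\infty$ at the zeros of $b$. Let $(z,x)$ be a random edge and $\eta=1/\log N$. With probability at least $1-\eta$, a proportion $\geq\eta$ of the edges at $z$ lead to points $x'$ with $\varphi(x')\leq\varphi(x)$. The same is true with $z$ and $x$ interchanged. Choose an edge for which both statements hold for the first $(\log N)/3$ functions, and pass to the ultrapower. Then, for every $\varphi$, the sets
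\begin{equation}\label{dense}
\{n\in Q_N:\varphi(\gamma_nz)\leq\varphi(x)\},\qquad\{n\in Q_N:\varphi(\gamma_n^{-1}x)\leq\varphi(z)\}
\end{equation}
have density $N^{-o(1)}$ in $Q_N$.

If $S\subseteq Q_N$ has density $N^{-o(1)}$ and $P$ is a polynomial of standard degree, Lagrange interpolation in one variable at a time gives $\sup_{[-N,N]^k}|P|\leq N^{o(1)}\max_S|P|$. Applying this to both sets in \eqref{dense}, we get
\[
\sup_{t\in[-N,N]^k}|a(\gamma_tz)|\leq N^{o(1)}|a(x)|\leq N^{o(1)}|a(z)|,\qquad a\in\OO .
\]
Thus $|U_\alpha a(z)|\leq N^{-|\alpha|+o(1)}|a(z)|$. By \eqref{UW}, $|W_\alpha a(z)|\leq N^{-2/3}|a(z)|$. This shows that $\ker z$ is stable and proves the first bound in \eqref{slow}. If $L^r$ annihilated $\K$ then, since $\mathfrak j_r$ is finitely generated, we would have $z_j\in V_r\subseteq V_j$ for most $j$, which is false.

Now let $g=a/b$ with $b(z)\neq0$, so that $b(x)\neq0$. Let $\varphi=h(a/b)$ and let $S$ be the first set in \eqref{dense}. The linear system $P(n)=g(\gamma_nz)P'(n)$, $n\in S$, has a non-zero solution in polynomials $P,P'$ of standard degree. By Cramer's rule it has one of height $\lesssim\varphi(x)+\log N$. Since $S$ lies in no hypersurface of standard degree, $g(\gamma_tz)=P(t)/P'(t)$ identically. So all Taylor coefficients of $g(\gamma_tz)$, including $g(z)$, have height $\lesssim\varphi(x)+\log N$. By symmetry $\varphi(x)\lesssim\varphi(z)+\log N$. The second bound in \eqref{slow} now follows from \eqref{UW}.
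\end{proof}

Each $Y\in L$ extends uniquely to the algebraic closure $\overline\K$. We write $\K^Y$ for its field of constants in $\K$, which is algebraically closed in $\K$.

\begin{lemma}\label{eigen}
(a) Assume a sequence in $a^{-1}\RR$, $0\neq a\in\RR$, satisfies a linear recurrence over $\K$. Then the roots of its minimal recurrence are integral over $\RR$.

(b) Assume $Y\in L$, $0\neq\alpha\in\overline\K$, and $Y\alpha=\lambda\alpha$, where $\lambda$ is algebraic over $\K^Y$ and integral over $\RR$. Then $\lambda=0$.
\end{lemma}

\begin{proof}
(a) Let $e$ be the order of the minimal recurrence. The blocks of $e$ consecutive terms generate a finitely generated $\RR$-module. This module spans $\K^e$ and is preserved by the companion matrix.

(b) Replacing $\alpha$ by a norm and $\lambda$ by an integer multiple, we may assume $\alpha\in\K(\lambda)$. Let $\lambda_i\in{}^*\mathbb C$ be the conjugates of $\lambda$, which are the same over $\K$ and over $\K^Y$, and let $\alpha_i$ be the corresponding conjugates of $\alpha$. Suppose $\Lambda=\max|\lambda_i|>0$. Avoiding finitely many hyperplanes, we find standard integers $n_i$ such that $|\sum n_i\lambda_{\varpi(i)}|\approx\Lambda$ for every permutation $\varpi$.

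Let $P$ be the minimal polynomial of $\sum n_i\lambda_i$ over $\K^Y$, of degree $e$. All its roots have modulus $\approx\Lambda$, and $P(Y)$ kills $\prod\alpha_i^{n_i}\in\K\otimes_{\K^Y}\overline{\K^Y}$. Taking a component, we find $0\neq g\in\K$ with $P(Y)g=0$. By \eqref{slow},
\[
\Lambda^e|g|\lesssim\sum_{j=1}^e\Lambda^{e-j}N^{-j/2}|g|,
\]
so $\Lambda\lesssim N^{-1/2}$. The non-leading coefficients of $\prod(y-\lambda_i)$ are therefore infinitesimal. They lie in ${}^*\Q$ and are integral over ${}^*\Z$, so they vanish.
\end{proof}

\section{Proof of Theorem \ref{gap}}\label{proofgap}

We derive a contradiction from Proposition \ref{point}, in four steps.
\medskip

{\bf Step 1.} \emph{The critical height.} For $\sigma\geq\log N$ let $\K_\sigma=\{g\in\K:h(g)\lesssim\sigma\}$. These are subfields, and they are $L$-stable by \eqref{slow}. They are algebraically closed in $\K$, since the height of a root of a polynomial is controlled by the heights of its coefficients. They form a chain, so there are only finitely many of them, and the largest is $\K$.

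Let $\F$ be the smallest one that is not annihilated by any $L^r$. It is finitely generated. Let $\sigma$ be $\log N$ plus the sum of the heights of a set of generators, so that $\F=\K_\sigma$. We observe that
\begin{equation}\label{denom}
\Sigma\subseteq\F\cap a^{-1}\RR\quad\Longrightarrow\quad q\Sigma\subseteq{}^*\Z\ \text{ for some }q\in{}^*\Z,\ q\geq1,\ \log q\lesssim\sigma .
\end{equation}
Indeed, the $\RR$-module generated by $\Sigma$ is generated by finitely many elements of $\Sigma$, and we take their common denominator.

For $g=a/b\in\F$ we have $L_\Z g\subseteq\F\cap b^{-2}\RR$. If $\sigma\lesssim\log N$, then \eqref{denom} and \eqref{slow} give $L^rg=0$ for large $r$, contrary to the choice of $\F$. Thus $\log N=o(\sigma)$. The field $\F_0=\{g\in\K:h(g)=o(\sigma)\}$ is then a smaller member of the chain, so it is annihilated by some $L^r$.

Increase $r$ until the $\F$-span $T\neq0$ of $L^{r'}$ in $\mathrm{Der}\,\F$ is the same for all $r'\geq r$. Let $I=L^r$, $I_\Z=L_\Z^r$, and $\B=\{g\in\F:Ig=0\}$. Then $\B\supseteq\F_0$, and $\B$ is algebraically closed in $\K$. By Lemma \ref{lie}(b),
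\begin{equation}\label{perfect}
[I,I]\text{ spans }T\text{ over }\F .
\end{equation}

For a projective point $P$ over $\F$, let $\bh(P)\in[0,\infty)$ be the standard part of $h(P)/\sigma$. Then
\begin{equation}\label{zero}
\bh(P)=0\quad\Longrightarrow\quad P\text{ is defined over }\B .
\end{equation}
Finally, let
\[
\mathcal Q=\{\eta\in T^*:\eta(I)\subseteq\B\}.
\]
This is a $\B$-vector space of dimension at most $\dim T$. In Steps 2 and 3 we show that $\mathcal Q\neq0$, and in Step 4 we show that this is impossible.
\medskip

{\bf Step 2.} \emph{A module of determinants.} Let $n=\dim T$, and choose $g_1,\ldots,g_n\in\F$ whose differentials form a basis of $T^*$. Let $M_\Z\subseteq\F$ be the additive group generated by the determinants $\det(Y_ig_j)$, $Y_1,\ldots,Y_n\in I_\Z$, and let $M$ be its $\B$-span.

The form $dg_1\wedge\ldots\wedge dg_n$ identifies $\Lambda^nT$ with $\F$. Under this identification the Lie derivative along $Y\in I$ becomes an operator $\tY=Y+c_Y$, $c_Y\in\F$. It is $\B$-linear, and it preserves $M_\Z$ if $Y\in I_\Z$. We have $M_\Z\subseteq a^{-1}\RR$ for some $a$. By \eqref{slow} and \eqref{denom}, there is a single $q$ such that
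\begin{equation}\label{bounded}
M_\Z\subseteq q^{-1}\,{}^*\Z\cap[-q,q],\qquad\log q\lesssim\sigma .
\end{equation}

Suppose first that $\dim_\B M<\infty$. Let $Y\in I_\Z$ and $m\in M_\Z$. The minimal recurrence over $\K$ of the sequence $(\tY^im)_i$ divides the one over $\B$, so it has coefficients in $\B$ and the two coincide. By Lemma \ref{eigen}(a), the eigenvalues of $\tY$ on $M$ are integral over $\RR$. The quotient of two eigenvectors in $M\otimes\overline\B\subseteq\overline\K$ is an eigenfunction of $Y$. So by Lemma \ref{eigen}(b), $\tY$ has only one eigenvalue. By Zariski density the same holds for all $\B$-linear combinations of these operators.

If $\dim M\geq2$, Engel's theorem gives independent $m_0,m_1\in M$ such that $g=m_1/m_0$ satisfies $Ig\subseteq\B$. Then $[I,I]g=0$, so $g\in\B$ by \eqref{perfect}, a contradiction. Thus $\dim M=1$. By Cramer's rule, the basis of $T^*$ dual to a basis of $T$ taken from $I_\Z$ then lies in $\mathcal Q$.
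\medskip

{\bf Step 3.} \emph{The characteristic variety.} Suppose now that $\dim_\B M=\infty$. Let $\mathcal D_j\subseteq\mathrm{Hom}_\B(M,\F)$ be the $\F$-span of the operators $\tY_1\cdots\tY_i$, where $0\leq i\leq j$ and $Y_1,\ldots,Y_i\in I$.

These spaces increase strictly. Indeed, suppose $\mathcal D_j=\mathcal D_{j+1}$. Then elements $m_l\in M$ independent over $\B$ would define $\F$-independent functionals on $\mathcal D_j$. To see this, take a shortest relation $\sum c_lDm_l=0$, $D\in\mathcal D_j$, with $c_1=1$, and apply $Y\in I$ to get $c_l\in\B$. This would give $\dim_\B M\leq\dim_\F\mathcal D_j$.

Taking principal symbols, $\mathcal S=\bigoplus_j\mathcal S_j$, with $\mathcal S_j=\mathcal D_j/\mathcal D_{j-1}$, is a graded quotient of the symmetric algebra of $T$. It has Krull dimension $e+1\geq1$, and $\nu_j:=\dim\mathcal D_j\approx j^{e+1}$.

Fix any $Y_0,\ldots,Y_{e+1}\in I_\Z$, and let $\mathfrak a$ be the kernel of the map $\F[y_0,\ldots,y_{e+1}]\to\mathcal S$, $y_i\mapsto Y_i$. Counting dimensions shows that $\mathfrak a\neq0$. Let $F$ be the greatest common divisor of its elements. We claim that
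\begin{equation}\label{hF}
\bh(F)=0 .
\end{equation}

Enlarge $\{Y_0,\ldots,Y_{e+1}\}$ to a finite set $\mathcal Y\subseteq I_\Z$ that spans $T$. Let $P_i$ be the Pl\"ucker point of the surjection onto $\mathcal S_i$ defined by the monomials of degree $i$ in $\mathcal Y$. Its coordinates $P_i(\mu)$ are the determinants of the sets $\mu$ of $\dim\mathcal S_i$ such monomials.

Choose $m_1,\ldots,m_{\nu_j}\in M_\Z$ such that evaluation at these elements is an isomorphism $\mathcal D_j\to\F^{\nu_j}$. Given sets $\mu_0,\ldots,\mu_j$, replace each monomial by a corresponding product $D$ of operators $\tY$, and form the Wronskian $\det(Dm_l)$. By block triangularity it equals $c\prod_{i\leq j}P_i(\mu_i)$, where $c\neq0$ does not depend on the $\mu_i$. All entries of these Wronskians lie in $M_\Z$. Heights add under the Segre embedding, so \eqref{bounded} gives
\begin{equation}\label{upper}
\sum_{i\leq j}\bh(P_i)\leq C\nu_j\leq C'j^{e+1},
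\end{equation}
with $C'$ independent of $j$.

For a lower bound, fix monomials that complete the image of $\F[y]_i$ to all of $\mathcal S_i$, and keep only the coordinates of $P_i$ obtained by adding to them monomials in $Y_0,\ldots,Y_{e+1}$. Up to signs, these form the Pl\"ucker point of the subspace $\mathfrak a_i\subseteq\F[y]_i$. Deleting coordinates does not increase the height, so $\bh(P_i)\geq\bh(\mathfrak a_i)$.

Write $\mathfrak a_i=F\mathfrak b$. By Gauss's lemma, multiplication by $F$ multiplies the $p$-adic norm of every polynomial by $\|F\|_p$. The same holds at the real place, up to standard constants. Taking exterior powers and using the product formula,
\[
\bh(\mathfrak a_i)=\bh(\mathfrak b)+\dim\mathfrak a_i\cdot\bh(F)\geq c\,i^{e+1}\bh(F)
\]
for all large $i$. So the left side of \eqref{upper} is at least $c'j^{e+2}\bh(F)$. Letting $j\to\infty$ proves \eqref{hF}. By \eqref{zero}, we may take $F$ with coefficients in $\B$.

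Let $\Omega$ be the fraction field of the quotient of $\mathcal S$ by a prime of dimension $e+1$, and let $\xi:T\to\Omega$ be the natural $\F$-linear map. Choose $Y_0,\ldots,Y_e\in I_\Z$ whose images form a transcendence basis of $\Omega$ over $\F$, and let $Y_{e+1}\in I_\Z$ be arbitrary. The relations among the $\xi(Y_i)$ form a principal ideal containing $\mathfrak a$, hence containing $F$. Therefore $\xi(Y_{e+1})$ is algebraic over $\B(\xi(Y_0),\ldots,\xi(Y_e))$.

It follows that the field $\B(\xi(I))$ is algebraically independent from $\F$ over $\B$. Since $\B$ is algebraically closed in $\F$, these two fields are linearly disjoint over $\B$. Expand $\xi|_I$ in a $\B$-basis of $\B(\xi(I))$. Each component is a map $I\to\B$ that respects all $\F$-linear relations holding in $T$, so it defines an element of $\mathcal Q$. Since $\xi\neq0$, we have $\mathcal Q\neq0$.
\medskip

{\bf Step 4.} \emph{The finite dimensional quotient.} Let $\mathfrak q$ be the dual of $\mathcal Q$ over $\B$, and let $\omega:I\to\mathfrak q$ be the evaluation map, whose image spans $\mathfrak q$. The Lie derivative along $Y\in I$ preserves $\mathcal Q$. Dually, we obtain a $\B$-linear representation $\rho$ of $I$ on $\mathfrak q$ with
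\[
\rho(Y)\omega(Y')=\omega([Y,Y'])=-\rho(Y')\omega(Y).
\]
In particular $\rho(Y)$ depends $\B$-linearly on $\omega(Y)$.

We claim that $\rho(Y)$ is nilpotent for every $Y\in I_\Z$. Assuming this, Zariski density and Engel's theorem give $0\neq\eta\in\mathcal Q$ that vanishes on $[I,I]$. This contradicts \eqref{perfect} and completes the proof.

Let $\lambda\in\overline\B$ be an eigenvalue of $\rho(Y)$. For $\eta\in\mathcal Q$ and $Y'\in I_\Z$, the sequence $\eta((\mathrm{ad}\,Y)^iY')$ has bounded denominators, because $\eta$ is a combination of the $dg_j$. So $\lambda$ is integral over $\RR$, by Lemma \ref{eigen}(a). In view of Lemma \ref{eigen}(b), it remains to find an eigenfunction of $Y$ in $\overline\K$ whose eigenvalue is a positive integer multiple of a conjugate of $\lambda$.

By Lemma \ref{lie}(c) there is a family $g$ with $Y\in L_g\subseteq I$. Let $\bt=(t_1,\ldots,t_l)$ and $\iota=g^*(t_1)\cdots g^*(t_l)$. This is an embedding $\K\to\K(\bt)$ that fixes $\B$. Let $\mathfrak P_l$ be the kernel of the map $\K\otimes\RR\to\K[\bt]$, $c\otimes a\mapsto c\,\iota(a)$. These primes decrease with $l$, so we may fix $l$ with $\mathfrak P_{l+1}=\mathfrak P_l$. Then $\mathfrak P_l$ is stable under the Taylor coefficients of $1\otimes g^*$, hence under $1\otimes Y$. Thus the field $E=\K\cdot\iota(\K)$ has a derivation $\partial$ that vanishes on $\K$ and satisfies $\partial\iota=\iota Y$. We extend it to $\K(\bt)$.

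Let $\Phi=\exp\rho(\log\iota)$. Since $\Phi\,\omega(Y')=\omega(\iota Y'\iota^{-1})$, this is an invertible matrix with entries in $\B[\bt]$. For the partial derivatives $\partial_i$ in the coordinates of $\bt$ we have finite sums
\[
\partial_i\iota(a)=\sum_\beta\bt^\beta\iota(Z_{i\beta}a),\qquad\partial_i\Phi=\Phi\sum_\beta\bt^\beta\rho(Z_{i\beta}),\qquad Z_{i\beta}\in L_g .
\]
Suppose that a derivation $\partial'=\sum c_i\partial_i$ satisfies $\partial'\iota=\iota Y'$ with $Y'\in L_g$. Any $\eta\in\mathcal Q$ has the form $\sum b_j\,dg_j$. Apply the identity $\partial'\iota=\iota Y'$ to $g_j$, multiply by $\iota(b_j)$, and sum over $j$. Since $\iota$ fixes $\B$, this gives $\sum c_i\bt^\beta\omega(Z_{i\beta})=\omega(Y')$. Hence $\partial'\Phi=\Phi\rho(Y')$.

The case $Y'=0$ shows that the entries of $\Phi$ are algebraic over $E$. The case $Y'=Y$, applied to an eigenvector of $\rho(Y)$, gives $0\neq\alpha\in\overline E$ with $\partial\alpha=\lambda\alpha$. Replacing $\alpha$ by a norm and $\lambda$ by a multiple, we may assume $\alpha\in E(\lambda)$.

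The field $E(\lambda)$ is generated over $\iota(\K)$ by constants of $\partial$. As in any differential field, these constants are linearly disjoint from $\iota(\K)$ over $C=\iota(\K^Y)$. So $\alpha=a/b$ with $a,b\in\iota(\K)\otimes_C\mathcal C$, where $\mathcal C$ is a finitely generated $C(\lambda)$-algebra of constants. Choose a $C(\lambda)$-homomorphism $\mathcal C\to\overline C$ that kills neither $a$ nor $b$. It preserves the identity $b\,\partial a-a\,\partial b=\lambda ab$. Applying $\iota^{-1}$ gives the required eigenfunction. \qed

\section{Proof of Theorem \ref{nil}}\label{proofnil}

Give $X_\alpha$ the weight $|\alpha|$, and let $N\circ x$ denote the associated dilations, so that $A_0(Nt)=N\circ A_0(t)$. Let $\psi_N$ be the $L^1$-normalized dilate of a function $\psi$ on the real group $\G_0^\#=\R^m$. Fix an even probability density $\phi\in C_c^\infty(\R^m)$.

The group law also makes $\Omega=\widehat\Z^m$ a compact group. The subgroups $q\Omega$ are normal, and their cosets are the residue classes modulo $q$. With $e(t)=e^{2\pi it}$ and $\theta\in(\Q/\Z)^m$, let
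\[
\chi_R(v)=\sum_{\mathrm{ord}\,\theta\leq R}e(\theta\cdot v)=\sum_{q\leq R}c_q\,q^m\mathbf 1_{q\Omega}(v),\qquad\Pi_{R,N}=\phi_{N/R}\cdot\chi_R .
\]
Here $|c_q|\leq R$, by M\"obius inversion. Thus $\chi_R$ is a central idempotent. Convolution with it is the orthogonal projection onto the span $\mathcal P_R$ of the functions of period at most $R$.

The same definitions apply to the subgroup $\G_j\subseteq\G_0$ spanned by the coordinates of weight $\geq j$, and we write $\Pi^{(j)}_{R,N}$ for the resulting kernel. We denote by $\|\cdot\|_{p\to p}$ the norm of a convolution operator, and by $O_1(\eta)$ a kernel with $\ell^1$ norm $\lesssim\eta$.

\begin{proposition}\label{Weyl}
Let $w$ be $1$-Lipschitz and supported in $[-1,1]^k$, and let $\mu=\sum_nN^{-k}w(n/N)\delta_{A_0(n)}$. There is $c>0$ such that $\|\mu-\mu*\Pi_{R,N}\|_{2\to2}\lesssim R^{-c}$ for $2\leq R\leq N^c$.
\end{proposition}

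\begin{proposition}\label{sample}
For $1<p<\infty$ and $\eps>0$ there is $C$ such that, if $\tau\geq R^C$, $\psi\in L^1(\G_0^\#)$, and $\nu$ is a probability measure on $\Omega$, then
\[
\big\|(\phi_\tau*\psi*\phi_\tau)\cdot(\nu*\chi_R)\big\|_{\ell^p(\G_0)\to\ell^p(\G_0)}\lesssim R^\eps\|\psi\|_{L^p(\G_0^\#)\to L^p(\G_0^\#)} .
\]
The same holds for the groups $\G_j$.
\end{proposition}

Since $\phi_\tau*\phi_{N/R}*\phi_\tau$ is close to $\phi_{N/R}$ when $N$ is much larger than $\tau$, it follows that
\begin{equation}\label{Pi}
\|\Pi^{(j)}_{R,N}\|_{p\to p}\lesssim R^\eps\qquad\text{ if }N\geq R^{C(p,\eps)} .
\end{equation}

Fix $p$ and a large constant $C_*$. For dyadic $R\geq2$ and $2^j\geq R^{C_*}$ let
\[
\ell_{R,j}=\mu_j*(\Pi_{R,2^j}-\Pi_{R/2,2^j}),
\]
with the convention $\Pi_{1,N}=0$. By Proposition \ref{Weyl}, \eqref{Pi}, and interpolation, $\|\mu_j-\sum_R\ell_{R,j}\|_{p\to p}$ decays exponentially in $j$. It therefore suffices to prove that, for some $c>0$,
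\begin{equation}\label{goal}
\Big\|\sup_J\Big|\sum_{j\leq J}\ell_{R,j}*f\Big|\Big\|_p\lesssim R^{-c}\|f\|_p .
\end{equation}

Let $\nu$ be the image under $A_0$ of the Haar measure of $\widehat\Z^k$. Comparing sums over residue classes with integrals, we have
\begin{equation}\label{major}
\mu_j*\Pi_{R,2^j}=(\psi^{j})_{2^j}\cdot(\nu*\chi_R)+O_1(R^C2^{-j}),\qquad\psi^j(x)=\int w_j(t)\phi_{1/R}(A_0(t)^{-1}x)\,dt .
\end{equation}
The functions $\psi^j$ have uniformly bounded supports and $L^1$ norms, integral $0$, and Lipschitz constants $O(R^C)$.

Hence $\ell_{R,j}=\ell_j+O_1(R^C2^{-j})$, where
\begin{equation}\label{ell}
\ell_j(x)=\sum_{\mathrm{ord}\,\theta\leq R}e(\theta\cdot x)(\psi^{j,\theta})_{2^j}(x),
\end{equation}
and the $\psi^{j,\theta}$ are $O(R^C)$-Lipschitz, with bounded supports and integrals $O(R^C2^{-j})$. We may arrange in addition that $\sum_x\ell_j(x)G(x)=0$ for all $G\in\mathcal P_R$. Indeed, it suffices to add multiples of $\phi$ of size $O(R^C2^{-j})$ to the $\psi^{j,\theta}$, because the matrix of the resulting linear system is $\mathrm{Id}+O(R^C2^{-j})$. The errors sum to $O_1(R^{-1})$, so we may use $\ell_j$ in \eqref{goal}.

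\begin{lemma}\label{signs}
For any finitely supported sequence $|\varkappa_j|\leq1$ we have $\|\sum_j\varkappa_j\ell_j\|_{p\to p}\lesssim R^{-c}$.
\end{lemma}

\begin{proof}
Proposition \ref{Weyl} gives $\|\ell_j\|_{2\to2}\lesssim R^{-c}$. The space $\mathcal P_R$ is invariant under translations and inversion. So the cancellation of the kernel at the smaller scale, together with the form \eqref{ell} of the other kernel, gives
\[
\|\ell_i*\ell_j^*\|_1+\|\ell_i^**\ell_j\|_1\lesssim R^C2^{-|i-j|}.
\]
By the Cotlar--Stein lemma, $\|\sum\varkappa_j\ell_j\|_{2\to2}\lesssim R^{-c}\log R$.

By interpolation it remains to prove the bound $R^\eps$ for each exponent $p_0\in(1,\infty)$. Let $\psi=\sum\varkappa_j(\psi^j)_{2^j}$ on $\G_0^\#$. Its $L^2$ operator norm is $O(\log R)$, by the Cotlar--Stein lemma, and its H\"ormander constant is $O(\log R)$. So $\|\psi\|_{p_0\to p_0}\lesssim\log R$, by Calder\'on--Zygmund theory \cite{St}. Replacing $\psi$ by $\phi_\tau*\psi*\phi_\tau$ changes the sum of the main terms in \eqref{major} by $O_1(R^C\tau R^{-C_*})$. Now apply Proposition \ref{sample}, with $R$ and with $R/2$.
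\end{proof}

We now prove \eqref{goal}. Let $Q=R!$, and let $J_0\lesssim R^2$ be such that $2^{J_0}\geq Q^2R^{C_*}$. Any sum over $j\leq J\leq J_0$ splits into sums over dyadic intervals, at most one of each length. By Lemma \ref{signs} and Khintchine's inequality, the supremum over $J\leq J_0$ contributes $O(R^{-c}\log R)$. Likewise
\begin{equation}\label{single}
\big\|\sup_j|\ell_j*f|\big\|_p\lesssim R^{-c}\|f\|_p .
\end{equation}

For $J>J_0$ let $\Phi_J$ be the probability measure on $Q\G_0$ proportional to $\phi_{2^J}$. The associated maximal operator $\mathcal M_Q$ is bounded on $\ell^p$ uniformly in $Q$, by the Vitali covering lemma on $Q\G_0$. We may assume that all sums are finite. With $F=\sum_{j>J_0}\ell_j*f$, we have
\[
\sum_{j>J}\ell_j*f=\Phi_J*F+\sum_{j>J}(\ell_j-\Phi_J*\ell_j)*f-\sum_{J_0<j\leq J}\Phi_J*\ell_j*f .
\]
The first term is controlled by $\mathcal M_Q$ and Lemma \ref{signs}. The terms with $|j-J|\leq C'\log R$ are controlled by $\mathcal M_Q$ and \eqref{single}.

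The characters in \eqref{ell} have period $Q$. So for $j>J$ the kernel $\ell_j-\Phi_J*\ell_j$ is bounded by $R^C2^{J-j}$ times the normalized indicator of a ball of radius $\approx2^j$. For $J_0<j\leq J$, the sum of $\ell_j$ over a residue class modulo $Q$ is $O(Q^{-m}R^CQ2^{-j})$. Hence $\Phi_J*\ell_j$ is bounded by $R^C(2^{j-J}+Q2^{-j})$ times the normalized indicator of a ball of radius $\approx2^J$. For large $C'$, the remaining terms therefore contribute at most $R^{-1}$ times the Hardy--Littlewood maximal function of $f$. This proves \eqref{goal}. \qed

\section{A Weyl inequality on nilpotent groups}\label{weyl}

We prove Proposition \ref{Weyl}. As in \cite{IMW} we pass to a high power of the operator. We then descend the weight filtration, in the manner of the degree lowering arguments of \cite{PePr}. We use the classical Weyl inequality in the following form, see \cite{StWa}, \cite{GrTa}. If a real polynomial $\sum\xi_\beta h^\beta$ of bounded degree satisfies $|\E_{h\in[1,H]^\kappa}e(\sum\xi_\beta h^\beta)|\geq\delta$, with $H\geq\delta^{-C}$, then there is $q\leq\delta^{-C}$ such that $\|q\xi_\beta\|_{\R/\Z}\leq\delta^{-C}H^{-|\beta|}$ for all $\beta\neq0$.

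Let $\pi$ be the left regular representation and let $\mathcal B$ be convolution with $(\mu^**\mu)^{*l}$. Then
\[
\mathcal B=N^{-\kappa}\sum_{n\in\Z^\kappa}a(n/N)\pi(P(n)),\qquad\kappa=2lk,
\]
where $a$ is Lipschitz with bounded support and $P(Nn)=N\circ P(n)$. By \eqref{dom} we may fix $l$ so that $P$ is dominant. We prove by downward induction on $j$ that, for some $c_j>0$,
\begin{equation}\label{ind}
\|\mathcal B(1-\Pi^{(j)}_{R,N})\|_{2\to2}\lesssim R^{-c_j},\qquad2\leq R\leq N^{c_j}.
\end{equation}
This is trivial for large $j$. The case $j=1$ implies the proposition, by \eqref{Pi} and the inequality $\|\mu*f\|^{2l}\leq\|\mathcal Bf\|\|f\|^{2l-1}$.

Assume \eqref{ind} for $j+1$. Suppose that $\|f\|\leq1$ and $\|\mathcal Bf\|\geq\delta$, where $\delta$ is small and $N\geq\delta^{-C}$. Apply \eqref{ind} with $R_1=\delta^{-C}$ and expand $\chi_{R_1}$. We find $q\leq R_1$ such that $\|\mathcal Bv\|\geq\delta^C$, where $v=\Phi*f$ and $\Phi$ is the smooth average over $q\G_{j+1}$ at scale $N/R_1$. Moreover $\|v\|\lesssim1$ and
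\begin{equation}\label{inv}
\|\pi(y)v-v\|\leq\delta^{-C}|N^{-1}\circ y|,\qquad y\in q\G_{j+1}.
\end{equation}

Let $\Delta_hP(n)=P(n)^{-1}P(n+h)$. Each coordinate of $\Delta_{h_j}\cdots\Delta_{h_1}P(n)$ is homogeneous in $(n,h_1,\ldots,h_j)$, of degree equal to its weight, and vanishes when some $h_i=0$. So the coordinates of weight $<j$ vanish. Those of weight $j$ form a multilinear map $T(h_1,\ldots,h_j)$ with values in a lattice $\Z^{m_j}$.

The components of $T$ are linearly independent. To see this, let $\varpi_n(h)$ be the weight $j$ part of the form $P^{-1}dP$ at $n$. Keeping only the terms linear in $h_1$, we find $T(h_1,n,\ldots,n)=(j-1)!\,\varpi_n(h_1)$. Since $P$ is dominant, $\varpi_n$ is onto for generic $n$.

Let $\eps=\delta^{C''}$, with $C''$ to be chosen last, and $H=\lfloor\eps N/q\rfloor$. The exponents $C$ below do not depend on $C''$. Shifting $n$ by $qh$, $h\in[1,H]^\kappa$, changes averages over $n$ by $O(\eps)$. So $j$ applications of van der Corput's inequality give
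\[
\mathrm{Re}\,\E_{n,h}\big\langle\pi(\Delta_{qh_j}\cdots\Delta_{qh_1}P(n))v,v\big\rangle\geq\delta^C,
\]
where $|n|\lesssim N$ and each $h_i$ is the difference of two independent uniform points of $[1,H]^\kappa$. The group element here is $(q^jT(h))\cdot y$, with $y\in q\G_{j+1}$ and $|N^{-1}\circ y|\lesssim\eps$. By \eqref{inv},
\begin{equation}\label{corr}
\mathrm{Re}\,\E_h\langle\pi(q^jT(h))v,v\rangle\geq\delta^C .
\end{equation}

Let $\mathcal C\subseteq\Z^{m_j}$ be a centered cube of side $\delta^{-C}H^j$, and let $u(x)=\mathbf 1_{\mathcal C}(x)\pi(q^jx)v$. By \eqref{inv},
\begin{equation}\label{pd}
\langle u(x'),u(x)\rangle=\langle\pi(q^j(x'-x))v,v\rangle+O(\delta^{-C}\eps),\qquad x,x'\in\mathcal C .
\end{equation}
Combining this with \eqref{corr} and Plancherel's theorem on $\Z^{m_j}$,
\[
\int\|\widehat u(\theta)\|^2\,|\E_he(\theta\cdot T(h))|\,d\theta\geq\delta^C|\mathcal C| .
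\]
Now use Weyl's inequality, the independence of the components of $T$, and the pigeonhole principle. There is $q'\leq\delta^{-C}$ such that $\|\widehat u\|^2$ has mass $\geq\delta^C|\mathcal C|$ on the set where $\|q'\theta\|\leq\delta^{-C}H^{-j}$.

Let $\rho_0$ be a smooth even probability measure on $q'\Z^{m_j}$ at scale $\delta^{C'}H^j$, with $C'$ large. Then $\|\rho_0*u\|^2\geq\delta^C|\mathcal C|$. Let $\rho$ be the image of $\rho_0$ under $x\mapsto q^jx$. Expanding the square and using \eqref{pd} again, we get
\begin{equation}\label{inverse}
\|\rho*\Phi*f\|=\|\rho*v\|\geq\delta^C .
\end{equation}

We now fix $C''$, and allow $C$ to depend on it. The kernel $\Psi=\rho*\Phi$ on $\G_j$ has the form $\psi_N\cdot G$. Here $G$ is bounded with period at most $\delta^{-C}$, and $\psi$ is $\delta^{-C}$-Lipschitz with bounded support. If $R\geq\delta^{-C}$ then $G*\chi_R=G$, and comparing sums with integrals gives
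\[
\Psi-\Psi*\Pi^{(j)}_{R,N}=O_1(\delta^{-C}R^{-1}+R^CN^{-1}).
\]
Take $\delta=R^{-c}$ with $c$ small, and $N\geq R^C$. Then \eqref{inverse} fails for every $f=(1-\Pi^{(j)}_{R,N})f_0/(1+\|\Pi^{(j)}_{R,N}\|_{2\to2})$ with $\|f_0\|\leq1$. So $\|\mathcal Bf\|<\delta$ for these $f$, and \eqref{ind} follows from \eqref{Pi}. \qed

\section{A sampling lemma}\label{sampling}

We prove Proposition \ref{sample}. The following lemma is a form of the Ionescu--Wainger theorem \cite{IoWa}, in the adelic formulation of \cite{Ta} and for the set of fractions used in \cite{KMPWW}. The counting argument is related to \cite{BlMa}. We call a measure $\nu$ on $\Omega$ \emph{$T$-uniform} if $|q^m\nu(B)-1|\leq1/T$ for every residue class $B$ of modulus $q\leq T$.

\begin{lemma}\label{IW}
For $1<p<\infty$ and $\eps>0$ there is $C$ such that every positive $R^C$-uniform measure $\nu$ satisfies $\|\chi_R*(f\nu)\|_{L^p(\Omega)}\lesssim R^\eps\|f\|_{L^p(\nu)}$.
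\end{lemma}

\begin{proof}
Assume first that $|f|\leq1$. Let $G=\chi_R*(f\nu)=\sum_{q\leq R}G_q$, where $G_q$ contains the frequencies of order $q$. We show that
\begin{equation}\label{2l}
\|G\|_{2l}\lesssim_{l,\eps}R^\eps
\end{equation}
for each integer $l$. We will use that, for $b\leq R^l$, only $O(R^\eps)$ integers up to $R$ have all their prime factors dividing $b$.

The integral of $G_{q_1}\overline{G_{q_2}}\cdots\overline{G_{q_{2l}}}$ vanishes unless each prime dividing some $q_i$ divides at least two of them. In that case the radical of $q_i$ is $\prod_{S\ni i}b_S$, where $S$ runs over the subsets of $\{1,\ldots,2l\}$ with $|S|\geq2$, and $b_S$ is the product of the primes dividing exactly the $q_i$ with $i\in S$. Each variable $b_S$ occurs in at least two factors. Applying the Cauchy--Schwarz inequality in each of them, and then the divisor bound, we get
\[
\int|G|^{2l}\lesssim R^\eps\int\Big(\sum_q|G_q|^2\Big)^l .
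\]

Let $E_b$ be the conditional expectation modulo $b$. Expand the last power, and condition the last factor on $b=q_1\cdots q_{l-1}$. Write $q_l=q'q''$, where all prime factors of $q'$ divide $b$ and $(q'',b)=1$. Then $E_b|G_{q_l}|^2=E_bE_{q'}|G_{q_l}|^2$. By induction the integral is $\lesssim R^\eps\Lambda^{2l}$, where
\[
\Lambda^2=\max_{q'\leq R}\Big\|E_{q'}\sum_{(q'',q')=1}|G_{q'q''}|^2\Big\|_\infty .
\]

Suppose the maximum is attained at $q'$ and $a\in\Omega$. Let $\mathfrak c(v)=\sum_{\mathrm{ord}\,\theta=q'}e(\theta\cdot v)$, so that $|\mathfrak c|\leq\sum_{b\mid q'}b^m\mathbf 1_{b\Omega}$. Let $W$ be the projection of the measure $\mathfrak c(a-\cdot)f\nu$ onto the frequencies whose order is at most $R/q'$ and prime to $q'$. By the Chinese remainder theorem $\Lambda=\|W\|_2$, and $W$ is independent of the residue modulo $q'$. By the Cauchy--Schwarz inequality and the uniformity of $\nu$,
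\[
\|W\|_2^2=\int\overline W\,\mathfrak c(a-\cdot)f\,d\nu\leq\sum_{b\mid q'}b^m\int_{a+b\Omega}|W|\,d\nu\lesssim R^\eps\|W\|_2 .
\]
This proves \eqref{2l}.

Thus $f\mapsto\chi_R*(f\nu)$ maps $L^\infty(\nu)$ to $L^{2l}(\Omega)$ with norm $O(R^\eps)$. Its adjoint has the same property, by \eqref{2l} for Haar measure and the bound $\int|G|^{2l}d\nu\leq2\int|G|^{2l}$ for $G\in\mathcal P_R$. So the operator maps $L^{(2l)'}(\nu)$ to $L^1(\Omega)$ with norm $O(R^\eps)$. It also maps $L^1(\nu)$ to $L^\infty(\Omega)$ with norm at most $R^{m+1}$. Interpolating the three bounds, with weight $1/(2l+1)$ on the last one, proves the lemma when $l$ is large.
\end{proof}

To prove Proposition \ref{sample}, define for $f\in\ell^p(\G_0)$
\[
\mathcal Sf(u,v)=\sum_{y\in\G_0}\phi_\tau(uy^{-1})\chi_R(v-y)f(y),\qquad(u,v)\in\G_0^\#\times\Omega .
\]
For each $u$ the measure $\nu_u=\sum_y\phi_\tau(uy^{-1})\delta_y$ is $R^C$-uniform, if $\tau$ exceeds a larger power of $R$. This follows by translating $u$ into the unit cube by an element of $\G_0$ and comparing sums with integrals.

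Apply Lemma \ref{IW} to $\nu_u$ and integrate in $u$. We obtain $\|\mathcal Sf\|_p\lesssim R^\eps\|f\|_p$ for all $1<p<\infty$, and by duality the same bound for $\mathcal S^*$. Since $\chi_R$ is a central idempotent, the operator in Proposition \ref{sample} is
\[
f\mapsto\mathcal S^*\big((\psi\otimes\nu)*\mathcal Sf\big).
\]
Convolution with $\nu$ is a contraction on $L^p(\Omega)$, and the proposition follows. \qed

\end{document}
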